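\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Classification of finite noncommutative fiber bundles]{Classification of finite noncommutative fiber bundles and of $\Theta$-deformed manifolds}
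\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the unital separable nuclear $C^*$-algebras whose primitive ideal space $X$ is Hausdorff and finite-dimensional, and whose simple quotients are finite, $\cZ$-stable and satisfy the UCT. The invariant consists of the $KK_X$-class of the algebra, its unit, and the $KK_X$-class of its embedding into the uniform tracial completion. The last ingredient cannot in general be replaced by the pairing with traces. A relative version allows non-simple fibers over a closed subset. It reduces the isomorphism problem for irrational $\Theta$-deformations of compact manifolds with torus actions to a problem in commutative topology. We solve that problem for the $\Theta$-deformed spheres of all dimensions, and we show that manifolds of different homotopy types can have isomorphic deformations.
\end{abstract}
\maketitle
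\tableofcontents

\section{Introduction}

The first examples of Rieffel's deformation \cite{Rie} are the noncommutative tori. For a real skew-symmetric $n\times n$ matrix $\Theta$, the algebra $C(\T^n_\Theta)$ is generated by unitaries $u_m$, $m\in\Z^n$, with
\[ u_mu_{m'}=e^{-\pi i\langle m,\Theta m'\rangle}u_{m+m'}. \]
If $\Theta$ is irrational, it is simple, and by a theorem of Phillips \cite{Phi} it is determined by its $K$-theory, unit and trace.

Most deformed algebras are not simple. An action of $\T^n$ on a compact manifold $M$ gives the toric noncommutative manifold $C(M_\Theta)$ of Connes and Landi \cite{CL}; the spheres of Natsume and Olsen \cite{NO} are examples. This algebra is a continuous field over $M/\T^n$ whose fibers are noncommutative tori of varying dimension. Kuzmin and Turowska \cite{KT} found the same kind of structure in the deformed CAR algebras $\mathsf{CAR}_\Theta$. By comparing fibers they obtained necessary conditions for isomorphism, and a classification for two generators. The classification problem for $C(M_\Theta)$ is posed in \cite{Wil}. Rational three-spheres are treated in \cite{Chi}, and principal noncommutative torus bundles are studied up to parametrized $KK$-equivalence in \cite{ENO}.

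These problems call for a theorem that produces an isomorphism of fields from $K$-theoretic data. For purely infinite fibers there is one, due to Kirchberg (see \cite{Gab}), and Dadarlat \cite{Dad1,Dad2} developed the theory of such fields. For finite fibers, the general results known to us concern strongly self-absorbing fibers \cite{DW,DP} and AF fibers over an interval \cite{DEN}.

In this paper we prove such a theorem for finite fibers. Let $A$ and $B$ be unital separable nuclear $C^*$-algebras with the same finite-dimensional Hausdorff primitive ideal space $X$. Assume that their simple quotients are finite, absorb the Jiang--Su algebra $\cZ$, and satisfy the UCT. Write $\iota_A\colon A\to\ol A$ for the embedding into the uniform tracial completion. We show (Corollary \ref{hausdorff}) that $A\simeq B$ over $X$ if and only if there are an isomorphism $\gamma\colon\ol A\to\ol B$ of the completions over $X$ and an invertible $\kappa\in KK_X(A,B)$ such that
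\begin{equation}\label{invariant}
\kappa[1_A]=[1_B],\qquad [\iota_B]\circ\kappa=[\gamma\circ\iota_A]\quad\text{in }KK_X(A,\ol B).
\end{equation}
No local triviality is assumed, and the trace simplices are arbitrary. The completion itself is determined by the trace simplex \cite{CCE}, but the second equation is strictly stronger than compatibility of $\kappa$ with traces (Proposition \ref{example}). The two conditions agree when the fibers have unique traces and $A$ is trivial or is assembled from finitely many simplices (Theorem \ref{computable}).

The fibers of $C(M_\Theta)$ over orbits of dimension at most one are commutative. We therefore prove a relative theorem (Theorem \ref{main}), which decides when an isomorphism given over a closed set extends to all of $X$. It yields a criterion for $C(M_\Theta)\simeq C(M'_{\Theta'})$ that involves only the undeformed manifolds and the Pfaffians of $\Theta$ and $\Theta'$ (Theorem \ref{toric}). The criterion applies to every smooth torus action on a compact connected manifold with an orbit of dimension at least two, for almost every $\Theta$. It does not cover rational $\Theta$.

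The general idea is the trace-kernel method of Schafhauser \cite{Sch1} and of Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}. That method classifies full embeddings, and a $C(X)$-linear map is not full unless $X$ is a point. We replace fullness by a fiberwise condition and prove absorption by induction on $\dim X$. A homotopy witnessing \eqref{invariant} then singles out a lift to the sequence algebra that is invariant under reparametrization, so Gabe's intertwining argument \cite{Gab2} applies without any computation of algebraic $K_1$. The final passage from an embedding to an isomorphism follows the idea of Schafhauser's $KK$-rigidity theorem \cite{Sch2}.

Section 2 collects definitions and the results we quote. Section 3 treats splittings of extensions of $C(X)$-algebras, and Section 4 applies this to the trace-kernel extension. Section 5 describes the completion when the fibers have unique traces. The classification theorems are proved in Section 6 and applied to deformed manifolds in Section 7.

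\section{$C(X)$-algebras and $KK$-theory}

Throughout, $X$ is a compact metrizable space of finite covering dimension, $Y\subsetneq X$ is closed (possibly empty), and $U=X\setminus Y$. We write $\cM(D)$ and $\cQ(D)$ for the multiplier and corona algebras of $D$, and $T(D)$ for its set of tracial states.

A $C(X)$-algebra is a $C^*$-algebra $D$ with a unital homomorphism from $C(X)$ to the center of $\cM(D)$. For $V$ open and $K$ closed, put $D(V)=C_0(V)D$ and $D|_K=D/D(X\setminus K)$. The fiber at $x$ is $D_x=D|_{\{x\}}$. The functions $x\mapsto\|d(x)\|$ are upper semicontinuous with maximum $\|d\|$, and $D$ is called continuous if they are continuous. Maps between $C(X)$-algebras are $C(X)$-linear unless stated otherwise.

We write $KK_X$ for Kasparov's $\mathcal RKK(X;\cdot,\cdot)$ \cite{Kas}, and we write products as compositions. For nonseparable $D$, the group $KK_X(A,D)$ is the direct limit over the separable $C(X)$-subalgebras of $D$. We use the usual formal properties \cite{Kas,MN,Gab}: the description by operator homotopies and degenerate cycles, mapping cone sequences, the Milnor sequence for an increasing union of ideals in the first variable, and the identities
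\[ KK_X(C(X)\otimes C,D)=KK(C,D),\qquad KK_X(A,D|_K)=KK_K(A|_K,D|_K). \]
Two homomorphisms $\phi,\psi\colon A\to E$ that agree modulo an ideal $I$ define a class $[\phi,\psi]\in KK_X(A,I)$, whose image in $KK_X(A,E)$ is $[\phi]-[\psi]$.

\begin{proposition}\label{kk}
Let $A$ and $B$ be separable nuclear continuous $C(X)$-algebras.
\begin{enumerate}
\item \textup{\cite{Bau}} The functor $KK_X(A,\cdot)$ has a six-term exact sequence for every extension of $C(X)$-algebras. Every surjection onto $A$ has a $C(X)$-linear completely positive contractive splitting, which is unital in the unital case.
\item \textup{\cite{Dad2}} An element $\kappa\in KK_X(A,B)$ is invertible if and only if every $\kappa_x\in KK(A_x,B_x)$ is invertible.
\end{enumerate}
\end{proposition}

\begin{definition}
A \emph{$KK$-section} of a unital homomorphism $p\colon E\to A$ is an element $\sigma\in KK_X(A,E)$ with $[p]\circ\sigma=1$ and $\sigma[1_A]=[1_E]$ in $K_0(E)$.
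\end{definition}

Below, $d_\tau(c)=\lim_k\tau(c^{1/k})$. A homomorphism is called full if it takes nonzero elements to full elements.

\begin{proposition}\label{z}
\leavevmode
\begin{enumerate}
\item \textup{\cite{HRW,TW}} A separable $C(X)$-algebra with $\cZ$-stable fibers is $\cZ$-stable. For separable algebras, $\cZ$-stability passes to quotients and to sequential inductive limits.
\item \textup{\cite{Ror2,Haa}} Let $D$ be unital, nuclear and $\cZ$-stable, and let $c,d\in M_k(D)_+$ with $d$ full. If $d_\tau(c)<d_\tau(d)$ for all $\tau\in T(D)$, then for each $\eps>0$ there is $v$ with $v^*v=(c-\eps)_+$ and $vv^*\in\ol{dM_k(D)d}$.
\item \textup{\cite{EK,KN,OPR}} Let $I$ be separable, stable and $\cZ$-stable, and let $D$ be unital, separable and nuclear. A full unital homomorphism $D\to\cQ(I)$ is conjugate, by a unitary of $\cM(I)$, to its direct sum with any unital trivial extension.
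\item \textup{\cite{FS,Jia}} For such $I$ and a separable $C^*$-algebra $S\subset\cQ(I)$, a unitary of $\cQ(I)\cap S'$ with trivial $K_1$-class is connected to $1$.
\end{enumerate}
\end{proposition}

In (4), the theorem of Farah and Szab\'o embeds $\cZ$ unitally in the commutant of any separable subalgebra of $\cQ(I)$. Thus every separable subset of $\cQ(I)\cap S'$ lies in a unital $\cZ$-stable subalgebra, to which Jiang's theorem applies.

\begin{definition}\label{admissible}
An \emph{admissible field} over $(X,Y)$ is a unital separable nuclear continuous $C(X)$-algebra $A$, with nonzero fibers satisfying the UCT, such that:
\begin{enumerate}
\item for $x\in U$, the fiber $A_x$ is simple and $\cZ$-stable, and $T(A_x)\neq\emptyset$;
\item if $x_k\in U$ tend to $y\in Y$ and $\tau_k\in T(A_{x_k})$, then every weak$^*$ limit point of $(\tau_k)$ in $T(A)$ is faithful as a trace on $A_y$.
\end{enumerate}
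It is \emph{monotracial} if $A_x$ has a unique tracial state $\tau_x$ for every $x\in U$.
\end{definition}

Condition (2) is empty if $Y=\emptyset$, and its analogue for $y\in U$ holds by simplicity. By Proposition \ref{z}(1), the ideal $A(U)$ is $\cZ$-stable, and so is $A|_K$ for compact $K\subset U$. Every extreme trace of $A|_K$ factors through a fiber.

\section{Splittings of fiberwise full extensions}

In this section we fix an extension of separable $C(X)$-algebras
\[ 0\to I\xrightarrow{\,j\,}E\xrightarrow{\,p\,}A\to0 \]
with $E$ unital, $A$ nuclear and continuous, and $I$ stable and $\cZ$-stable. Let $\lambda\colon E\to\cM(I)$ be the canonical map and $\beta\colon A\to\cQ(I)$ the Busby invariant. We assume that $\beta$ is \emph{fiberwise full}: the induced map $A_x\to\cQ(I_x)$ is full whenever $I_x\ne0$.

A dot denotes the image in $\cQ(I)$. A \emph{representation} is a unital $C(X)$-linear homomorphism into $\cM(I)$. As $I$ is stable, countable direct sums of representations are representations. We write $\pi\sim\pi'$ if there is a norm-continuous path of unitaries $u_t\in\cM(I)$ such that $t\mapsto u_t\pi(e)u_t^*-\pi'(e)$ belongs to $C_0([0,\infty),I)$ for every $e$.

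\begin{lemma}\label{absorption}
For every representation $\pi$ of $A$ one has $\lambda\oplus\pi p\sim\lambda$.
\end{lemma}

\begin{proof}
We use the absorption criterion of Dadarlat and Eilers \cite[Section 2]{DE2}, \cite[Section 2]{DE1}. By that criterion it is enough to prove the following for every representation $\pi$, infinite repeats included. Let $d\in I$ and put $\rho(e)=d^*\pi(p(e))d$. Then for each finite $F\subset E$ and $\eps>0$ there is $v\in I$ such that
\begin{equation}\label{domination}
\|(v^*ev-\rho(e))(x)\|<\eps,\qquad e\in F,
\end{equation}
at all $x\in X$. The criterion also requires $v$ to be bounded and $v^*b$ to be small for prescribed $b\in I$. Both follow by putting $1$ and $bb^*$ into $F$, because $\rho$ vanishes on $I$.

Fix a point $x$; we may assume $I_x\neq0$. Proposition \ref{z}(3) gives an isometry $W\colon\ell^2(I_x)\to I_x$ such that $W^*e(x)W-\pi_x^\infty(p(e)(x))$ is compact for all $e$. The diagonal entries of a compact operator tend to zero. Hence, if $W_k$ is the restriction of $W$ to the $k$th summand and $k$ is large, a lift of $W_kd(x)$ satisfies \eqref{domination} at $x$. By upper semicontinuity it does so near $x$.

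We now show, by induction on $\dim K$, that for all $F$ and $\eps$ one can satisfy \eqref{domination} on any closed set $K$. The empty set is trivial. Covering dimension and inductive dimension agree for $K$. So there are relatively open sets $V_1,\dots,V_r$ covering $K$, with $\dim\partial V_i<\dim K$, and elements $v_i$ satisfying \eqref{domination} on $V_i$ with $\eps/2$. The closed set $L=\bigcup_i\partial V_i$ has smaller dimension than $K$. The sets $O_i=V_i\setminus\bigcup_{k<i}\ol{V_k}$ are relatively open, pairwise disjoint, and cover $K\setminus L$.

Apply the induction hypothesis to $L$ and a larger finite set. We get $v_0$ satisfying \eqref{domination} with $\eps/2$, as well as
\[ \|(v_0^*ev_i)(x)\|<\eps/4,\qquad \|(v_i^*ev_0)(x)\|<\eps/4\qquad(e\in F,\ i\geq1), \]
on $L$, and hence on a neighborhood $O_0$ of $L$. Take a partition of unity $(f_i)$ on $K$ subordinate to $O_0,\dots,O_r$, and extend each $f_i$ to a positive function on $X$. At a point of $K$, at most one $f_i$ with $i\geq1$ is nonzero. Therefore $v=\sum_if_i^{1/2}v_i$ satisfies \eqref{domination} on $K$.
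\end{proof}

\begin{lemma}\label{paschke}
Let $\pi$ be a representation of $A$ with $\dot\pi$ fiberwise full, and let $\cD=\cQ(I)\cap\dot\pi(A)'$. Then $\pi\oplus\pi'\sim\pi$ for every representation $\pi'$. The maps
\begin{align*}
K_1(\cD)&\to KK_X(A,I),& [\dot v]&\mapsto[\pi,\pi,v],\\
K_0(\cD)&\to KK^1_X(A,I),& [\dot e]&\mapsto[\pi,2e-1]
\end{align*}
are isomorphisms.
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{absorption} for the split extension defined by $\pi$. The second is Paschke duality, with its usual proof (compare \cite{Tho}). After compression by the image of $1$, a cycle has unital left action. Add a degenerate cycle built on $\pi$. By the stabilization theorem and the first statement, the sum is unitarily equivalent to a cycle on $I$ whose left action is congruent to $\pi$, and is joined to $\pi$ by a path of such representations. This puts every cycle, and every operator homotopy, into the displayed form.

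The conjugating unitaries are unique up to unitaries of $\cD$. In the even case we use the same unitary on both graded halves, which is possible after adding $\pi^\infty$ and the infinite repeats of both left actions. A degenerate cycle gives the zero class in $K_*(\cD)$, since its infinite repeat is again a cycle. We obtain inverses to the two maps.
\end{proof}

In particular $1$ is equivalent to $1\oplus1$ over $\cD$. So $[1]=0$ in $K_0(\cD)$, and every element of $K_1(\cD)$ is the class of a unitary of $\cD$.

\begin{theorem}\label{splitting}
\leavevmode
\begin{enumerate}
\item Every $KK$-section $\sigma$ of $p$ is the class of a unital splitting.
\item Unital splittings $s,s'$ with $[s,s']=0$ in $KK_X(A,I)$ are approximately unitarily equivalent by unitaries in $1+I$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Proposition \ref{kk}(1) and Stinespring's construction give a representation $\pi$ and an isometry $V\in\cM(I)$ with $\beta=\dot V^*\dot\pi(\cdot)\dot V$. Then $\dot\pi$ is fiberwise full. The projection $\dot V\dot V^*\in\cD$ represents the class of the extension, which is zero because $[p]$ has a right inverse. By Lemma \ref{paschke}, $\dot V\dot V^*\oplus1_k$ is equivalent to $1_{k+1}$ for some $k$. Both $\beta$ and $\dot\pi$ absorb $\dot\pi$, so $\beta=\Ad v\circ\dot\pi$ for a unitary $v\in\cQ(I)$.

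Lift $v\oplus v^*$ to a unitary $W\in M_2(\cM(I))$. The homomorphism $\Ad W\circ(\pi\oplus0)$ lifts $\beta\oplus0$ and so defines $s_W\colon A\to M_2(E)$. The difference $\sigma-[s_W]$ lies in $j_*KK_X(A,I)$. If $d\in\cD$ is unitary and $W'$ is a unitary lift of $d\oplus d^*$, then $[s_{WW'}]-[s_W]$ is $j_*[d]$, up to a fixed sign. Replacing $v$ by $vd$ and $W$ by $WW'$, we may assume $[s_W]=\sigma$. Now $\dot W=v\oplus v'$ for some unitary $v'$.

The index of $v$ is $[W(1\oplus0)W^*]-[1\oplus0]\in K_0(I)$. Its image in $K_0(E)$ is $\sigma[1]-[1]=0$, and $j_*$ is injective because $[p]$ has a right inverse. As $K_1(\cM(I))=0$, we get $[v]=0$ in $K_1(\cQ(I))$. By Proposition \ref{z}(4), $v$ lifts to a unitary $w$. Then $\Ad w\circ\pi$ defines a unital splitting $s$. The unitary $W(w^*\oplus1)$ conjugates $\lambda s\oplus0$ to $\lambda s_W$ and is congruent to $1\oplus v'$. Hence $[s_W,s\oplus0]=0$ and $[s]=\sigma$.

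(2) We argue as in \cite{DE1}. Put $\pi=\lambda s$ and $\pi'=\lambda s'$. By Lemma \ref{paschke}, $\pi\sim\pi\oplus\pi'\sim\pi'$; let $(u_t)$ implement this. Then $\dot u_t\in\cD$, and $[\pi,\Ad u_t\circ\pi]=[\pi,\pi']=0$ by homotopy. Thus $[\dot u_t]=0$ in $K_1(\cD)$. By Proposition \ref{z}(4), $u_t$ is the product of a unitary in $1+I$ and finitely many unitaries $e^{ih}$, where $h=h^*\in\cM(I)$ commutes with $C=\pi(A)+I$ modulo $I$.

Let $(e_k)$ be an approximate unit of $I$ that is quasicentral for $C$. Then $[e_khe_k,c]\to[h,c]$ for $c\in C$, so $\Ad e^{ie_khe_k}\to\Ad e^{ih}$ pointwise on $C$. Hence $\Ad u_t|_C$ is a pointwise limit of conjugations by unitaries in $1+I$. Let $t\to\infty$.
\end{proof}

\section{The trace-kernel extension of a field}

Let $B$ be an admissible field. For $b\in B$ put
\[ \|b\|_2=\sup\{\tau(b^*b)^{1/2}:\tau\in T(B_x),\ x\in U\}. \]
Let $E_B$ be the algebra of bounded sequences $(b_n)$ in $B$ with $b_n|_Y$ independent of $n$, modulo sequences tending to zero in norm. Let $c_B\colon B\to E_B$ be the constant embedding. The bounded sequences in $B(U)$ with $\|b_n\|_2\to0$ form an ideal $J_B$, with quotient map $q\colon E_B\to E_B/J_B$. By polar decomposition, a unitary in $1+J_B$ is represented by unitaries $u_n\in1+B(U)$ with $\|u_n-1\|_2\to0$.

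\begin{definition}
The \emph{tracial completion} $\ol B\subset E_B/J_B$ is the image of the $\|\cdot\|_2$-Cauchy sequences. We put $\iota_B=qc_B\colon B\to\ol B$, and write $\ol B_0$ for the kernel of the natural map $\ol B\to B|_Y$.

A \emph{tracial isomorphism over} an isomorphism $\varphi\colon A|_Y\to B|_Y$ is an isomorphism $\ol A\to\ol B$ of $C(X)$-algebras that preserves $\|\cdot\|_2$ and induces $\varphi$.
\end{definition}

The map $\iota_B$ is injective, and $\|\cdot\|_2$ is a norm on $\ol B_0$. If $Y=\emptyset$, then $\ol B$ is the uniform tracial completion of \cite{Oza,CCE}.

Let $A$ be another admissible field and $\theta\colon A\to\ol B$ a unital homomorphism. Consider the extension
\[ 0\to J_B\to P_\theta\to A\to0,\qquad P_\theta=\{(a,e)\in A\oplus E_B:\theta(a)=q(e)\}. \]
Its splittings correspond to the lifts $A\to E_B$ of $\theta$.

\begin{lemma}\label{kernel}
\leavevmode
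\begin{enumerate}
\item For $a\in(J_B)_+$ and $\eps>0$ there is $v\in J_B$ with $v^2=0$ and $\|v^*v-a\|\le2\eps$.
\item Every separable subalgebra of $J_B$ lies in a separable $\cZ$-stable subalgebra.
\item Let $e\in P_\theta$ be a positive contraction whose image $a\in A$ satisfies $a(x)\ne0$. There are $f\in C(X)$ with $f(x)\neq0$ and finitely many $m_i\in\cM(J_B)$ such that $\sum_im_i^*em_i=f$ in $\cM(J_B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent $a$ by positive elements $a_n$ with compact supports in $U$. Let $K_n\subset U$ be a compact neighborhood of the support of $a_n$. For large $n$ we have $\tau(a_n)<\eps/3$ on $T(B|_{K_n})$, so
\[ d_\tau((a_n-\eps)_+)<\tfrac13,\qquad d_\tau((\eps-a_n)_+)>\tfrac23. \]
In particular $(\eps-a_n)_+$ is nonzero in each of the simple fibers of $B|_{K_n}$, and hence is full. Proposition \ref{z}(2) gives $v_n$ with $v_n^*v_n=(a_n-2\eps)_+$ and $v_n^2=0$. Extend $v_n$ by zero and put $v=(v_n)$.

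(2) Bounded sequences in $\cM(B(U))$ act as multipliers of $J_B$. Since $B(U)\simeq B(U)\otimes\cZ^{\otimes\infty}$, there are unital homomorphisms $\cZ\to\cM(B(U))$ that asymptotically commute with $B(U)$. A subsequence of them gives a unital map $\cZ\to\cM(J_B)$ commuting with a given separable $C^*$-algebra $S\subset J_B$. The image of $S\otimes\cZ$ is the required subalgebra.

(3) Let $(b_n)$ be positive contractions representing the second component of $e$. For $z\in U$ and $\tau\in T(B_z)$, the trace $\tau$ extends to $\ol B$, and $\tau\circ\theta$ is a tracial state of $A_z$. Moreover $\tau(b_n)\to\tau(\theta(a))$ uniformly in $z$ and $\tau$. Apply Definition \ref{admissible} to $A$ and use compactness of $T(A)$. We find $\delta>0$ and a closed neighborhood $V$ of $x$ such that $\tau(b_n)\geq2\delta$ for all large $n$, all $z\in V\cap U$ and all $\tau\in T(B_z)$.

Fix $k>1/\delta$ and a large $n$. For compact $K\subset V\cap U$, the element $(b_n-\delta)_+$ is full in $B|_K$ and has $d_\tau\geq\delta$. By Proposition \ref{z}(2) there is a column $v\in(B|_K)^k$ with $v^*v=1$ and with $vv^*$ in the hereditary subalgebra of $(b_n-\delta)_+\otimes1_k$. The column $m_K=\max(b_n,\delta)^{-1/2}v$ satisfies
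\[ m_K^*b_nm_K=1,\qquad \|m_K\|\le\delta^{-1/2}. \]

Choose $0\le f\le1$ supported in $V$ with $f(x)=1$. Choose a locally finite partition of unity $(g_l)$ on $U$ with compact supports and with $g_lg_{l'}=0$ for $|l-l'|\geq2$. Put $K_l=V\cap\operatorname{supp}g_l$. Sum the columns $(fg_l)^{1/2}m_{K_l}$ separately over even and over odd $l$. This gives two columns $m',m''$ over $\cM(B(U))$, of norm at most $\delta^{-1/2}$, with $m'^*b_nm'+m''^*b_nm''=f$. As $n$ varies, their $2k$ entries define the required multipliers.
\end{proof}

\begin{theorem}\label{lifts}
Every $KK$-section of $P_\theta\to A$ is the class of $(\id,\phi)$ for a unital lift $\phi\colon A\to E_B$ of $\theta$. Two unital lifts with $[\phi,\psi]=0$ in $KK_X(A,J_B)$ are approximately unitarily equivalent by unitaries in $1+J_B$.
\end{theorem}

\begin{proof}
The classes and equalities in question are realized in separable subalgebras. So it suffices to include any separable subset of $P_\theta$ in a subextension to which Theorem \ref{splitting} applies.

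Consider the elements $a=(a'-\frac12)_+$, where $a'$ runs through a countable dense set of positive contractions of $A$. Every nonzero ideal of a fiber $A_x$ contains a nonzero $a(x)$ of this form. Fix a positive contractive lift $e$ of each $a$. Choose countably many identities as in Lemma \ref{kernel}(3) such that the sets $\{f\neq0\}$ cover $\{x:a(x)\ne0\}$.

Start with a separable $C^*$-algebra $E_0\subset P_\theta$ that maps onto $A$ and contains the given subset, these lifts and $C(X)$. Given $E_k$, put $I_k=E_k\cap J_B$ and form $E_{k+1}$ by adjoining:
\begin{itemize}
\item a separable $\cZ$-stable subalgebra of $J_B$ containing $I_k$;
\item elements $v$ as in Lemma \ref{kernel}(1), for rational $\eps$ and a countable dense subset of $(I_k)_+$;
\item the products of $I_k$ with the chosen multipliers and their adjoints.
\end{itemize}
Let $E=\ol{\bigcup E_k}$. Then $I=E\cap J_B=\ol{\bigcup I_k}$ is $\cZ$-stable. It has the property in Lemma \ref{kernel}(1), so it is stable by the criterion of Hjelmborg and R{\o}rdam \cite{HR}. The chosen identities hold in $\cM(I)$ and show that the extension is fiberwise full.
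\end{proof}

\begin{lemma}\label{kone}
If $Y=\emptyset$, then $K_1(\ol B)=0$.
\end{lemma}

\begin{proof}
Since $M_k(\ol B)=\ol{M_k(B)}$, it is enough to write a unitary $u\in\ol B$ as a product of two exponentials. The self-adjoint contractions of $\ol B$ form a complete metric space under $\|\cdot\|_2$. Let $O_\eps$ be the open set of those $h$ for which there is $g\in C(\T)_+$ with $g(-1)=1$ and $\sup_{\tau\in T(B)}\tau(g(ue^{ih}))<\eps$.

We claim that $O_\eps$ is dense. Let $\|h\|\le1-\delta$. Write $B=B\otimes\cZ^{\otimes\infty}$, and let $k_n$ be the copy in the $n$th factor of a positive contraction of $\cZ$ with Lebesgue distribution. For $g\in C(\T)_+$ we have, uniformly in $\tau$,
\[ \tau\bigl(g(ue^{i(h+\delta k_n)})\bigr)\longrightarrow\int_0^1\tau\bigl(g(e^{i\delta s}ue^{ih})\bigr)\,ds\le\frac1\delta\int_0^{2\pi}g(e^{it})\,dt. \]
The convergence is checked on monomials, using that $k_n$ is asymptotically central and that $\cZ$ has a unique trace. If $g$ has small integral, then $h+\delta k_n\in O_\eps$ for large $n$. This proves the claim.

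By Baire's theorem some $h$ lies in every $O_\eps$. The spectral measures of $ue^{ih}$ then give uniformly small mass to small neighborhoods of $-1$. So continuous approximations to the argument function, applied to $ue^{ih}$, converge in $\|\cdot\|_2$ to a self-adjoint $h'\in\ol B$. We have $u=e^{ih'}e^{-ih}$.
\end{proof}

\section{Fields of hyperfinite factors}

Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. For closed sets $L\subset K\subset X$, let $\cR(K,L)$ be the $C(X)$-algebra of bounded $\|\cdot\|_2$-continuous functions $K\to\cR$ that vanish on $L$. Put $\cR(K)=\cR(K,\emptyset)$. Restrictions to closed subsets are surjective by Dugundji's extension theorem. The next two lemmas use the familiar technique of patching by approximately central projections; compare \cite{Oza,CCE}.

\begin{lemma}\label{patch}
Let $Z\subset X$ be open or closed. Let $a_j,b_j,c_j\colon Z\to\cR$ be $\|\cdot\|_2$-continuous functions whose supremum norms are square summable in $j$. For a unitary $w\in\cR$ put
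\[ d(x,w)=\sum_j\|wa_j(x)-b_j(x)w-c_j(x)\|_2^2,\qquad d(x)=\inf_wd(x,w). \]
For every continuous $\eps\colon Z\to(0,\infty)$ there is a $\|\cdot\|_2$-continuous unitary function $w$ with $d(x,w(x))<d(x)+\eps(x)$.
\end{lemma}

\begin{proof}
The functions $d(\cdot,w)$ are equicontinuous. So there are a locally finite partition of unity $(f_i)_{i\geq1}$ and unitaries $w_i$ with $d(x,w_i)<d(x)+\eps(x)/2$ wherever $f_i(x)\neq0$. Let $p_i(x)\in L^\infty[0,1]\subset\cR$ be the indicator functions of consecutive intervals of lengths $f_i(x)$. Then $W(x)=\sum_iw_i\otimes p_i(x)$ is a continuous unitary function with values in $\cR\,\bar\otimes\,\cR$.

Fix an isomorphism $\sigma_0\colon\cR\to\cR\,\bar\otimes\,\cR$. There is a norm-continuous path of unitaries $v_t$ such that $\sigma_t=\Ad v_t\circ\sigma_0$ equals $r\mapsto r\otimes1$ on $M_2^{\otimes k}\subset\cR$ for $t\geq k$. Indeed, the correction needed at each step lies in the connected unitary group of a relative commutant. Thus $\sigma_t(r)\to r\otimes1$ uniformly on $\|\cdot\|_2$-compact sets. It follows that
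\[ d\bigl(x,\sigma_t^{-1}(W(x))\bigr)\longrightarrow\sum_if_i(x)d(x,w_i) \]
locally uniformly in $x$. Take $w(x)=\sigma_{t(x)}^{-1}(W(x))$ for a sufficiently large continuous function $t$.
\end{proof}

\begin{lemma}\label{kr}
One has $K_1(\cR(K,L))=0$, and the trace identifies $K_0(\cR(K,L))$ with $C_0(K\setminus L,\R)$.
\end{lemma}

\begin{proof}
By the six-term sequence we may assume $L=\emptyset$. Kaplansky's theorem and partitions of unity show that $\cR(K)$ is the tracial completion of $C(K)\otimes\cZ$. So $K_1$ vanishes by Lemma \ref{kone}. A continuous $f\colon K\to[0,1]$ is the trace of the projection $x\mapsto1_{[0,f(x)]}$.

As $M_k(\cR)\simeq\cR$, it remains to show that projections $p,p'\in\cR(K)$ with equal traces are equivalent. At each $x$ they are conjugate by a unitary within $3\|p(x)-p'(x)\|_2$ of $1$ \cite{Con}. Apply Lemma \ref{patch} to $\|w-1\|_2^2+C\|wp(x)-p'(x)w\|_2^2$ with $C$ large. For each $\eps>0$ we get a unitary $w\in\cR(K)$ with
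\[ \|wpw^*-p'\|_2<\eps,\qquad\|w-1\|_2<3\|p-p'\|_2+\eps. \]
Iterate with summable errors. The products of the unitaries converge uniformly in $\|\cdot\|_2$ to a unitary conjugating $p$ to $p'$.
\end{proof}

By the UCT, for a separable nuclear UCT algebra $D$ it follows that
\begin{equation}\label{uct}
KK^i(D,\cR(K,L))=\Hom(K_i(D),C_0(K\setminus L,\R)),\qquad i=0,1.
\end{equation}

For an isomorphism $\varphi\colon A|_Y\to B|_Y$ put
\[ G_\varphi=\{(a,b)\in A\oplus B:\varphi(a|_Y)=b|_Y\}. \]
If $A$ and $B$ are monotracial, we call $\varphi$ \emph{compatible with traces} if $\tau_x(a)-\tau_x(b)\to0$ as $x\in U$ approaches $Y$, for all $(a,b)\in G_\varphi$. When $Y=\emptyset$ this condition is empty and $G_\varphi=A\oplus B$.

\begin{proposition}\label{gamma}
Let $A$ and $B$ be monotracial admissible fields. Then $\ol B_0\simeq\cR(X,Y)$. If $\varphi$ is compatible with traces, there is a tracial isomorphism over $\varphi$.
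\end{proposition}

\begin{proof}
By uniqueness, $\tau_x$ depends continuously on $x\in U$. For compact $K\subset U$, the tracial completion of $B|_K$ is a $W^*$-bundle over $K$. Its fibers are $\cR$ by \cite{Con}, and it is trivial by Ozawa's theorem \cite{Oza}, since $K$ is finite-dimensional. The group $\operatorname{Aut}(\cR)$ is contractible \cite{PT}, so the local trivializations can be replaced by one over all of $U$ (compare \cite{EP}).

We may therefore regard each $B_x$, $x\in U$, as a weakly dense subalgebra of $\cR$, so that all sections are $\|\cdot\|_2$-continuous. By Kaplansky's theorem and partitions of unity, $\ol B_0=\cR(X,Y)$ and
\[ \ol B=\{(b|_Y,\,b|_U+r):b\in B,\ r\in\cR(X,Y)\}. \]
The same holds for $A$. This finishes the proof if $Y=\emptyset$.

Otherwise, let $(a_j,b_j)$ be a square summable sequence with dense span in $G_\varphi$. Define $d$ as in Lemma \ref{patch}, with $Z=U$ and $c_j=0$. A sequence $x_n\in U$ approaching $Y$ defines two unital homomorphisms $G_\varphi\to\cR^\omega$, one through each coordinate, and they induce the same trace. As $G_\varphi$ is separable and nuclear, they are unitarily equivalent by Connes' theorem \cite{Con}. Hence $d(x)\to0$ as $x$ approaches $Y$.

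Lemma \ref{patch} with $\eps(x)=\dist(x,Y)$ gives a unitary function $w$ on $U$ such that $waw^*-b\in\cR(X,Y)$ for all $(a,b)\in G_\varphi$. Then $\varphi\oplus\Ad w$ is a tracial isomorphism.
\end{proof}

\begin{definition}
An admissible field $A$ is \emph{constructible} if $X$ has a finite triangulation, with $Y$ a subcomplex, having the following property. For each closed $k$-simplex $\Delta$ there are a flag of faces $\Delta_0\subset\dots\subset\Delta_k=\Delta$ and unital inclusions $D_0\subset\dots\subset D_k$, injective on $K_1$, such that
\[ A|_\Delta\simeq\{f\in C(\Delta,D_k):f(\Delta_j)\subset D_j\text{ for all }j\}. \]
\end{definition}

Locally trivial fields over finite simplicial pairs are constructible.

\begin{proposition}\label{detect}
Let $A$ be an admissible field that is constructible or of the form $C(X)\otimes D$. An element $\mu\in KK_X(A,\cR(X,Y))$ is zero if the induced maps $K_0(A_x)\to K_0(\cR)=\R$ vanish for all $x\in U$.
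\end{proposition}

\begin{proof}
For $C(X)\otimes D$ this is \eqref{uct}. For constructible $A$, we show that the image of $\mu$ in $KK_X(A,\cR(K,Y))$ vanishes for all subcomplexes $K\supset Y$, attaching one simplex $\Delta$ at a time. The kernel of $\cR(K\cup\Delta,Y)\to\cR(K,Y)$ is $N=\cR(\Delta,\partial\Delta)$. By exactness, it suffices to treat $(X,Y)=(\Delta,\partial\Delta)$. Write $h^i=KK^i_\Delta(\cdot,N)$.

Let $V\subset\Delta$ be open. Let $\Gamma_V$ be the space of continuous real functions on $V$ that vanish on $V\cap\partial\Delta$. We claim that
\begin{equation}\label{open}
h^i(C_0(V)\otimes D)=\Hom(K_i(D),\Gamma_V),
\end{equation}
naturally in the separable nuclear UCT algebra $D$.

Exhaust $V$ by open sets $O_n$ with $\ol{O_n}\subset O_{n+1}$, and put $N_n=\cR(\ol{O_n},\ol{O_n}\cap\partial\Delta)$. The kernel of $N\to N_n$ is annihilated by $C_0(O_n)$. So this map induces an isomorphism on $KK^i_\Delta(C_0(O_n)\otimes D,\cdot)$, and restriction factors as
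\[ h^i(C_0(O_{n+1})\otimes D)\to KK^i(D,N_n)\to h^i(C_0(O_n)\otimes D). \]
The two inverse systems are thus interlaced. By \eqref{uct}, the system $KK^i(D,N_n)$ has surjective connecting maps, because surjections of real vector spaces split. The Milnor sequence now gives \eqref{open}.

Put $V_0=\Delta$, $V_j=\Delta\setminus\Delta_{j-1}$ and $A^j=\sum_{l\le j}C_0(V_l)\otimes D_l$, so that $A^k=A$. By hypothesis and \eqref{open}, $\mu$ vanishes on each $C_0(V_j)\otimes D_j$, in particular on $A^0$. Suppose that it vanishes on $A^{j-1}$. Let $C$ and $C'$ be the mapping cones of the inclusions
\[ C_0(V_j)\otimes D_{j-1}\subset C_0(V_j)\otimes D_j,\qquad A^{j-1}\subset A^j. \]
The map $C\to C'$ is an isomorphism over $V_j$, and elsewhere both algebras have contractible fibers. So it is a $KK_\Delta$-equivalence by Proposition \ref{kk}(2).

The class $\mu|_{A^j}$ comes from some $\nu\in h^1(C')=h^1(C)$, and $\nu$ has zero image in $h^0(C_0(V_j)\otimes D_j)$. Since $K_1(D_{j-1})\to K_1(D_j)$ is injective and $\Gamma_{V_j}$ is divisible, \eqref{open} shows that $h^1(C_0(V_j)\otimes D_j)\to h^1(C_0(V_j)\otimes D_{j-1})$ is onto. Hence $h^1(C)\to h^0(C_0(V_j)\otimes D_j)$ is injective. Thus $\nu=0$ and $\mu|_{A^j}=0$.
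\end{proof}

\section{Classification of admissible fields}

For a tracial isomorphism $\gamma\colon\ol A\to\ol B$ over $\varphi$, let $H_\gamma$ be the algebra of triples $(a,b,f)$ with $(a,b)\in G_\varphi$, $f\in C([0,1],\ol B)$, and
\[ f(0)=\gamma\iota_A(a),\qquad f(1)=\iota_B(b),\qquad f(t)|_Y=b|_Y\text{ for all }t. \]
It has projections $p_A$ and $p_B$ onto $A$ and $B$, and it fits into an extension
\begin{equation}\label{graph}
0\to C_0((0,1),\ol B_0)\to H_\gamma\to G_\varphi\to0.
\end{equation}
The following is our main result.

\begin{theorem}\label{main}
Let $A$ and $B$ be admissible fields over $(X,Y)$, and let $\varphi\colon A|_Y\to B|_Y$ be an isomorphism. The following are equivalent.
\begin{enumerate}
\item $\varphi$ extends to an isomorphism of $C(X)$-algebras $A\to B$.
\item There are a tracial isomorphism $\gamma$ over $\varphi$ and a $KK$-section $\sigma$ of $p_A\colon H_\gamma\to A$ such that $\kappa=[p_B]\circ\sigma\in KK_X(A,B)$ is invertible.
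\end{enumerate}
\end{theorem}

\begin{proof}
An isomorphism extending $\varphi$ induces a tracial isomorphism, and its graph, with constant paths, splits $p_A$. So (1) implies (2). Assume (2) and put $\theta=\gamma\iota_A$.

\smallskip
\emph{Step 1: an invariant lift.} Let $\widetilde P$ be the algebra of triples $(a,e,f)$, where $a\in A$, $e\in E_B$, and $f$ is a path in $E_B/J_B$ from $\theta(a)$ to $q(e)$. Constant paths give a map $P_\theta\to\widetilde P$ over $A$. On kernels it is the inclusion of $J_B$ into the mapping cone of $q$, which has contractible quotient. It therefore induces an isomorphism on $KK_X(A,\cdot)$ and on $K_0$. Through the obvious map $H_\gamma\to\widetilde P$, the class $\sigma$ thus determines a $KK$-section $\sigma'$ of $P_\theta\to A$. By Theorem \ref{lifts} there is a unital lift $\phi\colon A\to E_B$ of $\theta$ with $[(\id,\phi)]=\sigma'$. In particular $[\phi]=[c_B]\circ\kappa$.

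Let $\eta\colon\mathbb N\to\mathbb N$ tend to infinity. The endomorphism $\eta^*\colon(b_n)\mapsto(b_{\eta(n)})$ of $E_B$ preserves $J_B$, and the induced map fixes $\ol B$ pointwise. So $\eta^*$ acts on $P_\theta$ and on $\widetilde P$, and it fixes the image of $H_\gamma$. Hence it fixes $\sigma'$. As $P_\theta\to A$ splits, $KK_X(A,J_B)\to KK_X(A,P_\theta)$ is injective, and so $[\eta^*\phi,\phi]=0$. By Theorem \ref{lifts}, $\eta^*\phi$ and $\phi$ are approximately unitarily equivalent by unitaries in $1+J_B$.

\smallskip
\emph{Step 2: an embedding.} For each $a$ choose a sequence $(\phi_n(a))$ representing $\phi(a)$. Given a finite $F\subset A$ and $\eps>0$, for all large $n$ and all $m\geq n$ there is a unitary $u\in1+B(U)$ with
\[ \|u-1\|_2<\eps,\qquad\|u\phi_m(a)u^*-\phi_n(a)\|<\eps\quad(a\in F). \]
Otherwise we could let $\eta(n)$ be a bad $m$ for infinitely many $n$, contradicting Step 1.

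Take increasing finite sets $F_k$ with dense union. Choose $n_1<n_2<\cdots$ and unitaries $u_k$ as above for $F_k$, $\eps=2^{-k}$, $n=n_k$ and $m=n_{k+1}$. Put $w_k=u_1\cdots u_{k-1}$. The limit
\[ \Phi(a)=\lim_kw_k\phi_{n_k}(a)w_k^* \]
exists for $a\in\bigcup F_k$, and hence for all $a$, since $\limsup\|\phi_n(a)-\phi_n(a')\|\le\|a-a'\|$. With $w=(w_k)$ and $\eta(k)=n_k$ we have $c_B\Phi=\Ad w\circ\eta^*\phi$. So $\Phi\colon A\to B$ is a unital $C(X)$-linear homomorphism extending $\varphi$, and $[c_B]\circ[\Phi]=[c_B]\circ\kappa$.

The constant embedding of $B_x$ into $\ell^\infty(B_x)/c_0(B_x)$ is injective on $K$-theory. Hence $\Phi_x$ and $\kappa_x$ induce the same map $K_*(A_x)\to K_*(B_x)$, and this map is bijective. By the UCT and Proposition \ref{kk}(2), $[\Phi]$ is invertible.

The sequence $(w_k)$ is $\|\cdot\|_2$-Cauchy. So $\gamma'=\Ad q(w)\circ\gamma$ is a tracial isomorphism over $\varphi$, and $\iota_B\Phi=\gamma'\iota_A$. Thus $\Phi$ is injective and preserves $\|\cdot\|_2$. It induces $\Phi_\infty\colon E_A\to E_B$, which takes $J_A$ into $J_B$. By $\|\cdot\|_2$-continuity, $\Phi_\infty$ induces $\gamma'$ on $\ol A$.

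\smallskip
\emph{Step 3: an isomorphism.} Put $\theta'=\gamma'^{-1}\iota_B\colon B\to\ol A$, and consider
\[ 0\to J_A\to P_{\theta'}\to B\to0. \]
The formula $s_0(a)=(\Phi(a),c_A(a))$ defines a unital map $A\to P_{\theta'}$, and $[s_0]\circ[\Phi]^{-1}$ is a $KK$-section. Theorem \ref{lifts} gives a unital lift $\psi\colon B\to E_A$ of $\theta'$ with $[(\Phi,\psi\Phi)]=[s_0]$. Since the extension splits, $[\psi\Phi,c_A]=0$ in $KK_X(A,J_A)$.

Both $\Phi_\infty\psi$ and $c_B$ lift $\iota_B$, and
\[ [\Phi_\infty\psi,c_B]\circ[\Phi]=(\Phi_\infty)_*[\psi\Phi,c_A]=0. \]
So $[\Phi_\infty\psi,c_B]=0$. By Theorem \ref{lifts}, $\psi\Phi$ is approximately unitarily equivalent to $c_A$, and $\Phi_\infty\psi$ to $c_B$.

Identify $A$ with $\Phi(A)$. Let $F\subset A$ and $F'\subset B$ be finite, and let $\eps>0$. Choose unitaries $v\in1+J_B$ and $v'\in1+J_A$ with
\[ \|v^*bv-\psi(b)\|<\eps\quad(b\in F\cup F'),\qquad\|v'^*\psi(a)v'-a\|<\eps\quad(a\in F). \]
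A sufficiently late term of a unitary sequence representing $vv'$ is a unitary $u\in1+B(U)$ with
\[ \|u^*au-a\|<2\eps\quad(a\in F),\qquad\dist(u^*bu,A)<\eps\quad(b\in F'). \]
By the one-sided intertwining argument \cite[Proposition 2.3.5]{Ror1}, some isomorphism $A\to B$ is a pointwise limit of conjugates of $\Phi$ by products of such unitaries. It is $C(X)$-linear and extends $\varphi$.
\end{proof}

\begin{corollary}\label{hausdorff}
Let $A$ and $B$ be unital separable nuclear $C^*$-algebras with finite-dimensional Hausdorff primitive ideal spaces. Assume that their simple quotients are finite, $\cZ$-stable and satisfy the UCT. Then $A\simeq B$ if and only if, for some identification of both primitive ideal spaces with a space $X$, there are a tracial isomorphism $\gamma$ and an invertible $\kappa\in KK_X(A,B)$ satisfying \eqref{invariant}.
\end{corollary}

\begin{proof}
Necessity is clear. The algebras are continuous fields over $X$ with simple fibers, which have traces by \cite{Ror2,Haa}. So they are admissible over $(X,\emptyset)$. The boundary map of \eqref{graph} takes $(1,\kappa)\in KK_X(A,A\oplus B)$ to $\pm([\gamma\iota_A]-[\iota_B]\circ\kappa)=0$. Thus $(1,\kappa)$ lifts to $\sigma\in KK_X(A,H_\gamma)$. By Lemma \ref{kone}, $K_0(H_\gamma)\to K_0(A\oplus B)$ is injective, so $\sigma[1]=[1]$. Apply Theorem \ref{main}.
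\end{proof}

For monotracial fields, call $\kappa\in KK_X(A,B)$ \emph{trace preserving} if $\tau_x\circ\kappa_x=\tau_x$ on $K_0(A_x)$ for all $x\in U$.

\begin{theorem}\label{computable}
Let $A$ and $B$ be monotracial admissible fields, with $A$ constructible or of the form $C(X)\otimes D$. An isomorphism $\varphi\colon A|_Y\to B|_Y$ extends to an isomorphism $A\to B$ if and only if $\varphi$ is compatible with traces and $G_\varphi\to A$ has a $KK$-section whose image $\kappa\in KK_X(A,B)$ is invertible and trace preserving.

In particular, for $Y=\emptyset$, the fields are isomorphic if and only if there is an invertible trace preserving $\kappa\in KK_X(A,B)$ with $\kappa[1]=[1]$.
\end{theorem}

\begin{proof}
Necessity follows by taking the graph of an isomorphism. Conversely, let $\gamma$ be given by Proposition \ref{gamma}. The boundary map of \eqref{graph} takes the $KK$-section to some $\mu\in KK_X(A,\cR(X,Y))$. Evaluation at $x\in U$ shows that $\mu$ induces $\pm(\tau_x-\tau_x\circ\kappa_x)=0$ on $K_0(A_x)$. So $\mu=0$ by Proposition \ref{detect}, and the section lifts to $KK_X(A,H_\gamma)$. The lift preserves the unit because $K_1(\cR(X,Y))=0$. Apply Theorem \ref{main}.
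\end{proof}

Part (1) of the next corollary is a finite counterpart of Dadarlat's triviality criterion for fields of Kirchberg algebras \cite{Dad1}.

\begin{corollary}
Let $B$ be a monotracial admissible field over $(X,\emptyset)$.
\begin{enumerate}
\item Let $D$ be a fiber of $B$. Then $B\simeq C(X)\otimes D$ over $X$ if and only if there is a graded homomorphism $K_*(D)\to K_*(B)$ that takes $[1]$ to $[1]$ and induces a trace preserving isomorphism onto each $K_*(B_x)$.
\item A constructible monotracial field $A$ is Morita equivalent to $B$ over $X$ if and only if there is an invertible $\kappa\in KK_X(A,B)$ such that, for every $x$, the map $\tau_x\circ\kappa_x$ is a positive multiple of $\tau_x$ on $K_0(A_x)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both conditions are clearly necessary. In (1), the UCT lifts the homomorphism to $KK(D,B)=KK_X(C(X)\otimes D,B)$. The lift is invertible by Proposition \ref{kk}(2), and Theorem \ref{computable} applies.

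In (2), write $\kappa[1]=[p_1]-[p_2]$. Then $\tau(p_1)>\tau(p_2)$ for all $\tau\in T(B)$. By Proposition \ref{z}(2), $\kappa[1]=[p]$ for a full projection $p\in M_k(B)$. Theorem \ref{computable} gives $A\simeq pM_k(B)p$.
\end{proof}

Some hypothesis on $A$ is needed in Theorem \ref{computable}.

\begin{proposition}\label{example}
There are non-isomorphic monotracial admissible fields $A$ and $B$ over $([0,1],\emptyset)$ with an invertible trace preserving $\kappa\in KK_{[0,1]}(A,B)$ such that $\kappa[1]=[1]$.
\end{proposition}

\begin{proof}
Let $D$ be an irrational rotation algebra with generators $u,v$. Embed it unitally in a simple AF algebra $D'$ with a unique trace \cite{PV}. Let $\alpha_t(u)=e^{2\pi it}u$ and $\alpha_t(v)=v$. Let $C$ consist of the pairs $(d,f)$ with $d\in D$, $f\in C_b((0,1]\times[0,1],D')$ and
\[ \lim_{x\to0}\sup_s\|f(x,s)-\alpha_{s/x}(d)\|=0. \]
This is a nuclear continuous field in the variable $x$. Its fiber is $D$ at $0$ and $C([0,1],D')$ elsewhere. Let $A$ and $B$ be its images under evaluation at $s=0$ and at $s=1$. Both evaluations are unital fiberwise $KK$-equivalences, which gives $\kappa$.

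Over a closed interval $K\subset(0,1]$ both fields equal $C(K,D')$, whose unitary group is connected. For a unitary $w=\prod_ke^{2\pi ih_k}$ of this algebra, the function $x\mapsto\sum_k\tau(h_k(x))$ is determined by $w$ up to the trace of a $K_0$-class, hence up to a constant. This is the de la Harpe--Skandalis determinant. So each unitary of $A$ or $B$ has a determinant function on $(0,1]$, defined up to a constant.

An isomorphism must fix the point $0$, the only one whose fiber has nonzero $K_1$. It therefore preserves boundedness of determinant functions. These functions are all bounded for $A\subset C([0,1],D')$. But the unitary $x\mapsto e^{2\pi i/x}u$ of $B$ has determinant function $1/x$.
\end{proof}

\section{Classification of $\Theta$-deformed manifolds}

Let $\T^n$ act smoothly on a compact connected manifold $M$, with principal orbits of dimension at least two. Put $X=M/\T^n$. For $x\in X$, let $L_x\subset\Z^n$ be the annihilator of the stabilizer, that is, the character lattice of the orbit. Let $M_1$ be the union of the orbits of dimension at most one, and let $Y=M_1/\T^n$. Then $U=X\setminus Y$ is open and dense.

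Write $\alpha$ for the dual action on $C(\T^n_\Theta)$. Following \cite{CDV}, we realize the deformation as
\[ C(M_\Theta)=\{f\in C(M,C(\T^n_\Theta)):f(tz)=\alpha_t(f(z))\text{ for }t\in\T^n,\ z\in M\}. \]
It is a nuclear continuous $C(X)$-algebra with fibers $C^*(u_m:m\in L_x)$. The canonical trace of $C(\T^n_\Theta)$ gives a continuous family of faithful traces $\tau_x$, $x\in X$.

By Elliott's computation \cite{Ell}, the evaluations of the field $t\mapsto C^*(u_m:m\in L)\subset C(\T^n_{t\Theta})$ over $[0,1]$ are isomorphisms on $K$-theory. This identifies the $K$-theory of each of its fibers with $K^*(\widehat L)=\Lambda L$, naturally in $L\subset\Z^n$. With a suitable sign convention, the trace at $t=1$ becomes the functional
\[ \pf_\Theta(m_1\wedge\dots\wedge m_{2k})=\pf\bigl(\langle m_i,\Theta m_j\rangle\bigr)_{i,j},\qquad\pf_\Theta(1)=1. \]

\begin{definition}
The matrix $\Theta$ is \emph{irrational on $M$} if, for each $x\in U$, the only $m\in L_x$ with $\langle m,\Theta L_x\rangle\subset\Z$ is $m=0$.
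\end{definition}

This holds for every $M$ if $1$ and the entries $\Theta_{ij}$, $i<j$, are rationally independent.

\begin{lemma}\label{deformed}
If $\Theta$ is irrational on $M$, then $C(M_\Theta)$ is a constructible monotracial admissible field over $(X,Y)$, with center $C(X)$. Its restriction to $Y$ is $C(M_1)$, and $\tau_y$ is integration over the orbit $y$ for $y\in Y$.
\end{lemma}

\begin{proof}
All fibers satisfy the UCT. Those over $U$ are simple noncommutative tori, so they have unique traces and are $\cZ$-stable \cite{BKR,Phi}. Condition (2) of Definition \ref{admissible} holds because the $\tau_x$ are faithful and continuous on $X$. A central element $a$ satisfies $a(x)=\tau_x(a)1$ on the dense set $U$, and hence everywhere.

By Illman's theorem \cite{Ill}, $X$ has a finite triangulation of the following kind. The preimage of each simplex is $(\Delta\times\T^n)/{\sim}$, where the orbits over $\Delta_j\setminus\Delta_{j-1}$ are $\T^n/H_j$ for a chain $H_0\supset\dots\supset H_k$. So $Y$ is a subcomplex, and we may take $D_j=C^*(u_m:m\in H_j^\perp)$. The inclusions are injective on $K$-theory by Elliott's description.

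Finally, $u_{km}=u_m^k$. Hence $f\mapsto f\otimes u_m$, for $f\in C(M_1)$ of weight $m$, extends to an isomorphism $C(M_1)\to C(M_\Theta)|_Y$ with the stated property.
\end{proof}

In the following theorem, primes refer to a second action as above, possibly of a torus of another dimension.

\begin{theorem}\label{toric}
Let $\Theta$ be irrational on $M$ and $\Theta'$ irrational on $M'$. Then $C(M_\Theta)\simeq C(M'_{\Theta'})$ if and only if, for some identification of $(X',Y')$ with $(X,Y)$ by a homeomorphism, there exist:
\begin{enumerate}
\item a homeomorphism $g\colon M_1\to M_1'$ over $Y$ that preserves the invariant probability measures of the orbits;
\item a $KK$-section of the restriction $C(M\cup_gM')\to C(M)$, whose image $\kappa\in KK_X(C(M),C(M'))$ induces for each $x\in U$ an isomorphism $\kappa_x\colon\Lambda L_x\to\Lambda L'_x$ with $\pf_{\Theta'}\circ\kappa_x=\pf_\Theta$.
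\end{enumerate}
\end{theorem}

\begin{proof}
An isomorphism preserves centers, and so it identifies the orbit spaces. It also identifies $Y$ with $Y'$, since these are the sets of commutative fibers. By Lemma \ref{deformed} and the density of $U$, the isomorphisms $\varphi$ over $Y$ that are compatible with traces are those induced by a map $g$ as in (1). It remains to translate the $KK$-condition of Theorem \ref{computable}.

Let $\mathbb A$ be the algebra of continuous sections of $t\mapsto C(M_{t\Theta})$, $t\in[0,1]$, whose image in $C(M_1)$ is independent of $t$. Define $\mathbb A'$ in the same way, and let $\mathbb G$ be the pullback of $\mathbb A$ and $\mathbb A'$ along $g$. These are nuclear continuous $C(X)$-algebras. Their evaluations at $t=0$ and $t=1$ are isomorphisms over $Y$, and are $KK$-equivalences on the other fibers by Elliott's computation and the UCT. By Proposition \ref{kk}(2) they are unital $KK_X$-equivalences. They commute with the projections of $\mathbb G$ onto $\mathbb A$ and $\mathbb A'$.

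Consequently the $KK$-sections of $G_\varphi\to C(M_\Theta)$ correspond to those of $C(M\cup_gM')\to C(M)$. Over $Y$ the image $\kappa$ is the class of an isomorphism. So $\kappa$ is invertible exactly when each $\kappa_x$, $x\in U$, is bijective on $K$-theory. Preservation of traces is the Pfaffian condition.
\end{proof}

For $I\subset\{1,\dots,n\}$, let $\Theta_I$ be the corresponding principal submatrix. We put $\pf\Theta_\emptyset=1$, and $\pf\Theta_I=0$ for $|I|$ odd. Let $\T^n$ act in the standard way on $S^{2n-1}\subset\mathbb C^n$ and $S^{2n}\subset\mathbb C^n\times\R$.

\begin{corollary}\label{spheres}
Let $n\geq2$, and let $\Theta$ and $\Theta'$ be irrational on $S^{2n-1}$. The following are equivalent.
\begin{enumerate}
\item $C(S^{2n-1}_\Theta)\simeq C(S^{2n-1}_{\Theta'})$.
\item $C(S^{2n}_\Theta)\simeq C(S^{2n}_{\Theta'})$.
\item After a permutation of the indices of $\Theta'$, for every $I$ one has
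\[ \pf\Theta_I\in\pm\pf\Theta'_I+\sum_{J\subsetneq I}\Z\pf\Theta'_J. \]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $S(x)$ be the set of nonzero complex coordinates of an orbit $x$, so that $L_x=\Z^{S(x)}$. The open sets $V_I=\{x:I\subset S(x)\}$ are connected. Let $(e_I)$ be the standard basis of $\Lambda\Z^n$.

The even sphere is the unreduced suspension of the odd one, so (1) implies (2).

Let $\Psi$ be an isomorphism as in (2). The induced homeomorphism of the orbit space preserves the rank $2^{|S(x)|}$ of the $K$-theory of the fibers. It therefore permutes the connected sets $\{S(x)=I\}$, $I\neq\emptyset$, and respects their closure relations. After permuting indices, we may assume that it preserves each of them.

Let $p$ be a projection in a matrix algebra over $C^*(u_m:m\in\Z^I)$. Then $x\mapsto\Psi_x(p)$ is a continuous map from $V_I$ to the projections over $C(\T^n_{\Theta'})$, so its class is constant. Hence, for a principal orbit $x$, the trace preserving automorphism $K_0(\Psi_x)$ of $\Lambda^{\rm ev}\Z^n$ preserves every $\Lambda^{\rm ev}\Z^I$. The same holds for its inverse. It thus takes $e_I$ into $\pm e_I+\sum_{J\subsetneq I}\Z e_J$, which gives (3).

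Assume (3), and let $M=S^{2n-1}$ and $N=M\cup_{M_1}M$. For $|I|$ even and positive, choose an even element $e'_I\in\pm e_I+\sum_{J\subsetneq I}\Z e_J$ with $\pf_{\Theta'}(e'_I)=\pf\Theta_I$. Otherwise put $e'_I=e_I$.

The phases of the coordinates embed $C_0(V_I)\otimes C(\T^I)$ in $C(M)$, and $V_I\cap Y=\emptyset$ for $|I|\geq2$. So $C(N)$ contains $C_0(V_I)\otimes(C(\T^I)\oplus C(\T^I))$ for $|I|\geq2$, and the diagonal copy of $C_0(V_I)\otimes C(\T^I)$ for $|I|\le1$. The pairs $(e_I,e'_I)$ therefore define
\[ \zeta\in KK_X(F,C(N)),\qquad F=\bigoplus_IC_0(V_I\times\R^{|I|}). \]
Let $\xi,\xi'\in KK_X(F,C(M))$ be its two restrictions. At a point $x$ they correspond to the bases $(e_I)$ and $(e'_I)$, $I\subset S(x)$, of $\Lambda L_x$. So both are invertible. The summand $I=\emptyset$ is the inclusion of the unit. Hence $\zeta\circ\xi^{-1}$ is a $KK$-section as in Theorem \ref{toric}, and (1) follows.
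\end{proof}

\begin{corollary}\label{lens}
Let $M=L(5,1)\times\T^2$ and $M'=L(5,2)\times\T^2$, where $L(5,r)$ denotes a three-dimensional lens space, with their standard $\T^4$-actions. These manifolds are not homotopy equivalent. Nevertheless $C(M_\Theta)\simeq C(M'_{\Theta'})$ for suitable irrational $\Theta$ and $\Theta'$.
\end{corollary}

\begin{proof}
The covers belonging to the torsion subgroups of the fundamental groups are homotopy equivalent to $L(5,1)$ and $L(5,2)$. These are not homotopy equivalent, because $\pm2$ is not a square modulo $5$.

For $L(5,r)\times\T^2$ we have $X=[0,1]$ and $Y=\emptyset$. Put $W=\Z e_3\oplus\Z e_4$. The lattices at the endpoints and in the interior are
\[ L_0=5\Z e_1\oplus W,\qquad L_1=5\Z e_2\oplus W,\qquad L^{(r)}=\{ke_1+le_2:k+rl\in5\Z\}\oplus W. \]
We first show that the triple $(\Lambda^+L^{(r)};\Lambda^+L_0,\Lambda^+L_1)$ of $\Z/2$-graded groups determines the function algebra up to unital $KK_X$-equivalence. Here $\Lambda^+$ is the part of positive degree.

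For a graded free group $Z$ and an open set $V$, let $Z_V$ be the corresponding sum of copies of $C_0(V)$ and $C_0(V\times\R)$. Let $Q$ be a cone in $KK_X$ of the morphism
\[ (\Lambda^+L_0\oplus\Lambda^+L_1)_{(0,1)}\to(\Lambda^+L_0)_{[0,1)}\oplus(\Lambda^+L_1)_{(0,1]}\oplus(\Lambda^+L^{(r)})_{(0,1)} \]
given by $(a,b)\mapsto(a,b,-a-b)$. Up to suspension and stabilization, $Q$ is an extension of these algebras, so we may take it nuclear and continuous. The natural morphism from the right side to the function algebra vanishes on the left side, and so it factors through $Q$. Together with the unit it gives a morphism on $C(X)\oplus Q$ that is bijective on the $K$-theory of each fiber, and hence invertible. Thus an isomorphism of triples is induced by a unital $KK_X$-equivalence.

Now
\[ \Lambda L^{(r)}=\Lambda W\oplus\{e_1\wedge a+e_2\wedge b:a+rb\in5\Lambda W\}\oplus(5e_1\wedge e_2\wedge\Lambda W), \]
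where $a,b\in\Lambda W$. The matrix $g=\left(\begin{smallmatrix}2&5\\5&12\end{smallmatrix}\right)$ lies in $GL_2(\Z)$ and is congruent to $2$ modulo $5$. Let it act on both $\Lambda^{\rm ev}W\simeq\Z^2$ and $\Lambda^{\rm odd}W=W$. Define $\kappa\colon\Lambda L^{(1)}\to\Lambda L^{(2)}$ by $(a,b)\mapsto(ga,b)$ on the middle summand and by the identity on the other two. This gives an isomorphism of triples.

Choose algebraically independent real numbers $s,t,c,\xi_1,\xi_2$, and let $\xi=(\xi_1,\xi_2)$. Put
\begin{gather*}
\Theta_{12}=\Theta'_{12}=s,\qquad\Theta_{34}=\Theta'_{34}=t,\qquad(\Theta_{13},\Theta_{14})=\xi g,\qquad(\Theta'_{13},\Theta'_{14})=\xi,\\
(\Theta_{23},\Theta_{24})=(\Theta'_{23},\Theta'_{24})=c\,\xi(g-1).
\end{gather*}
Since $\det(g-1)\neq0$, the entries above the diagonal of either matrix, together with $1$, are rationally independent. By construction $\pf_{\Theta'}\circ\kappa=\pf_\Theta$ in degrees $0$ and $2$. In degree $4$ this holds because $\xi g-\xi$ is proportional to $(\Theta_{23},\Theta_{24})$, so that $\pf\Theta=\pf\Theta'$. Theorem \ref{toric} gives the isomorphism.
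\end{proof}

\begin{remark}
The algebras of Kuzmin and Turowska also belong to this framework. Deforming the realization of $\mathsf{CAR}_1^{\otimes n}$ from \cite[Section 6]{KT} embeds $\mathsf{CAR}_\Theta$ in $C([0,\frac12]^n,M_{2^n}\otimes C(\T^n_\Theta))$. So it is a continuous field with a continuous family of faithful traces. By \cite[Sections 7 and 8]{KT}, its fibers are matrix algebras over noncommutative tori. If all $\Theta_I$ with $|I|\geq2$ are irrational, the fibers are simple off the union $Y$ of the coordinate axes. Then $\mathsf{CAR}_\Theta$ is admissible over $([0,\frac12]^n,Y)$, and Theorem \ref{main} applies to it.
\end{remark}

\end{document}
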